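\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\is}{\operatorname{is}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\head}[1]{\par\bigskip\noindent{\bf #1}\par\nobreak\medskip}
\newcommand{\stat}[2]{\par\medskip\noindent{\bf #1} {\it #2}\par\smallskip}
\newcommand{\pf}{\noindent{\bf Proof.} }

\begin{document}

\title{On the abelian groups which are multiplicative groups of fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Fuchs asked which abelian groups are isomorphic to the multiplicative group of a field. We answer this question for groups of any cardinality and fields of any prescribed characteristic. A group $G$ occurs in characteristic zero if and only if it has infinite rank, its torsion subgroup is locally cyclic with an element of order $2$, and it satisfies one condition imposed by cyclotomic extensions. In characteristic $p$ the answer depends only on the torsion subgroup of $G$, the rank of $\bigcap_n G^{p^n}$ and the cardinalities of $G$ and $G/G^p$. The proof places larger and larger subgroups of $G$ in the multiplicative groups of the fields they generate, and controls these fields by Kummer theory and the Dirichlet unit theorem. In particular, there exist infinite fields whose multiplicative group is indecomposable.
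\end{abstract}

\head{Introduction}

Abelian groups are written multiplicatively, and ``free'' means free abelian. Let $G$ be an abelian group. Its torsion subgroup is denoted by $t(G)$, and its \emph{rank} is the dimension of $G\otimes\Q$. The \emph{isolator} $\is_G(A)$ of a subgroup $A$ consists of the elements of $G$ which have a positive power in $A$. The subgroup $A$ is \emph{isolated} if $G/A$ is torsion-free. For a prime $p$ we put $G^{(p)}=\bigcap_nG^{p^n}$. We write $\delta(G)$ for the set of primes $\ell$ such that $G^\ell=G$ and $G$ has an element of order $\ell$.

If $K$ is a field, then $K^*$ is its multiplicative group and $K^s$ is its separable closure. The group of all roots of unity in $\overline\Q$ is denoted by $\mu$. An extension $L$ of $K$ is called \emph{radical} if $L=K(B)$, where $K^*\le B\le L^*$ and $B/K^*$ is a torsion group with no element of order $\operatorname{char}K$.

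The problem of characterizing the multiplicative groups of fields among abelian groups is Problem 69 in the book of Fuchs [6]. The answer for torsion groups is classical, since the field is then algebraic over a finite field. The class of all such groups is not first-order axiomatizable (see [14]). Dicker [5] gave a criterion which asks for an auxiliary function encoding the addition, so it does not describe the structure of the group. Skolem [15], Iwasawa [7] and May [9, 10] found many fields whose multiplicative group is free modulo torsion. May [9] also proved that every abelian group with locally cyclic torsion subgroup is a \emph{direct factor} of the multiplicative group of some field. For divisible groups the problem was solved through work of Adler [1], Contessa, Mott and Nichols [4] and Oman [12]. Chebolu and Lockridge [3] determined the fields with indecomposable multiplicative group, except for infinite fields of characteristic $2$, where existence was left open. We know of no earlier solution of the general problem, even for countable torsion-free groups.

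In this paper we solve the problem completely (theorems 5.1 and 5.2). An abelian group $G$ is the multiplicative group of a field of characteristic zero if and only if
\begin{itemize}
\item[(A1)] $t(G)$ is locally cyclic and has an element of order $2$;
\item[(A2)] $G$ has infinite rank;
\item[(A3)] $G$ has an element of order $q$ whenever $q$ is a prime such that all prime divisors of $q-1$ belong to $\delta(G)$.
\end{itemize}
It is the multiplicative group of a field of characteristic $p>0$ if and only if
\begin{itemize}
\item[(B1)] $t(G)$ is locally cyclic and has no element of order $p$, and together with an element of order $n$ it has an element of order $p^f-1$, where $f$ is the order of $p$ modulo $n$;
\item[(B2)] the rank of $G^{(p)}$ is zero or infinite;
\item[(B3)] either $G^p=G$ or $|G/G^p|=|G|$.
\end{itemize}

We start from the method which Tushev [16] used for prime ideals of group algebras. He regards an abelian group $A$ of finite rank as a subgroup of the multiplicative group of the field it generates. Kummer theory shows that this field is an induced module over a smaller field, and the unit theorem limits the roots which the smaller field can contain. We use the same two facts to construct fields. The first shows that when we adjoin the roots prescribed by $G$, no other roots of old elements appear. The second shows that the new elements of the field form a free group modulo those roots. Free generators can be sent to elements of $G$ which have not yet been used, and the process can be repeated. Adjunction of radicals is also the basis of May's construction [9]. The additional task here is to absorb the complementary factor into $G$.

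Section 1 contains the Kummer theory we need. In section 2 we prove that certain quotients of multiplicative groups are free. The main results there are proposition 2.5, which allows us to iterate radical extensions of any cardinality, and proposition 2.7, which deals with inseparable extensions. In section 3 a countable part of $G$ is realized by an algebraic extension of $\Q$. This is where (A3) enters, because radicals such as $\sqrt{-3}$ can generate new roots of unity. In section 4 we pass from a realized subgroup to the whole group by transcendental extensions. The characterization and its consequences are obtained in section 5.

We use without comment that subgroups of free groups are free, and that a subgroup with free quotient is a direct factor.

\head{1. Kummer theory and radical extensions.}

The first lemma is a form of Kneser's theorem [8]; compare [16, theorem 1.3].

\stat{Lemma 1.1.}{Let $L=K(B)$ be a radical extension, with $B$ as in the definition. Suppose that all roots of unity of $L$ lie in $K$. Then $L=\bigoplus_bKb$, where $b$ runs over a transversal to $K^*$ in $B$, and $\is_{L^*}(K^*)=B$.}

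\pf Put $R=\is_{L^*}(K^*)$. Since $L/K$ is separable, $R/K^*$ has no element of order $\operatorname{char}K$. Let $z\in R$ have degree $d$ over an intermediate field $F$. The norm of $z$ from $F(z)$ to $F$ is $\zeta z^d$ for a root of unity $\zeta$. Then $\zeta\in L$, so $\zeta\in K$ and $z^d\in F$. Hence $d$ is the order of $z$ modulo $F^*$, and the minimal polynomial of $z$ is $X^d-z^d$.

Let $z_1,\dots,z_r\in R$ be distinct modulo $K^*$. By the above, the degree of $K(z_1,\dots,z_r)$ over $K$ is nonzero in $K$, and the trace of $z_iz_j^{-1}$ is zero for $i\ne j$. Dividing a linear relation by $z_j$ and taking the trace, we see that the $z_i$ are linearly independent over $K$. As $B$ spans $L$ over $K$, both assertions follow.

\medskip
We say that $K$ is \emph{closed} in an extension $L$ if $L\cap K^s=K$. In this case restriction identifies $\Gal(LK^s/L)$ with $\Gal(K^s/K)$.

\stat{Lemma 1.2.}{Let $K$ be closed in $L$. Let $B$ be an abstract abelian group containing $L^*$ such that $B/K^*$ is torsion-free and $B/L^*$ is a torsion group with no element of order $\operatorname{char}K$. Then $B$ can be embedded in $(L^s)^*$ over $L^*$, and the field $L'=L(B)$ satisfies
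$$L'\cap LK^s=L,\qquad \is_{L'^*}(L^*)=B .$$
In particular, $K$ is closed in $L'$.}

\pf The group $(L^s)^*$ is $\ell$-divisible for every prime $\ell\ne\operatorname{char}K$, so the inclusion of $L^*$ extends to a homomorphism $B\to(L^s)^*$. The kernel meets $L^*$ trivially and is therefore torsion. Since $t(B)\le K^*$, the kernel is trivial.

Let $b\in B\cap LK^s$. The elements $\sigma(b)/b$, for $\sigma\in\Gal(LK^s/L)$, are roots of unity, so they form a cocycle with values in $(K^s)^*$. By Hilbert's theorem 90, $b=cz$ with $c\in K^s$ and $z\in L$. Then $c\in B$, and a power of $c$ lies in $L\cap K^s=K$. Hence $c\in K^*$. We have shown that $B\cap LK^s=L^*$.

By lemma 1.1 over the field $LK^s$, a transversal to $L^*$ in $B$ is linearly independent over $LK^s$. It spans $L'$ over $L$, and therefore $L'\cap LK^s=L$. So $K$ is closed in $L'$ and contains all roots of unity of $L'$. Lemma 1.1 for $L'/L$ gives the remaining equality.

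\head{2. On free quotients of multiplicative groups.}

The following criterion is in the spirit of N\"obeling's theorem [11] on groups of integer-valued functions. It needs no countability assumption.

\stat{Lemma 2.1.}{Let $\Gamma$ be a profinite group and let $V$ be a discrete $\Gamma$-module. If the group $V^H$ of fixed points is free for every open normal subgroup $H$, then $V$ is free.}

\pf Let $\lambda$ be the least cardinality of a family $(H_\beta)_{\beta<\lambda}$ of open normal subgroups whose intersection acts trivially on $V$. We use induction on $\lambda$. The case of finite $\lambda$ is the hypothesis.

Let $\lambda$ be infinite. Put $\Gamma_0=\Gamma$, $\Gamma_\beta=\bigcap_{\gamma<\beta}H_\gamma$ and $V_\beta=V^{\Gamma_\beta}$. Stabilizers are open and $\Gamma$ is compact, so the $V_\beta$ form a continuous ascending chain with union $V$. For $\beta<\lambda$ the submodule $V_{\beta+1}$ is free by induction. The homomorphism
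$$v\longmapsto(\sigma(v)/v)_{\sigma\in\Gamma_\beta/\Gamma_{\beta+1}}$$
embeds $V_{\beta+1}/V_\beta$ in a finite direct power of $V_{\beta+1}$. Thus $V_0$ and all factors of the chain are free, and so is $V$.

\medskip
The next proposition is due to Iwasawa [7]. We include the short proof.

\stat{Proposition 2.2.}{If $F$ is a number field, then $F(\mu)^*/\mu$ is free.}

\pf Put $V=F(\mu)^*/\mu$. Let $H$ be an open subgroup of $\Gal(F(\mu)/F)$, let $M$ be its fixed field and let $\chi:H\to\widehat\Z^*$ be the cyclotomic character. There is an even integer $w>0$ such that $\chi(H)$ contains every unit congruent to $1$ modulo $w$. Choose $\tau\in H$ so that $\chi(\tau)$ equals $1+w$ at the primes dividing $w$ and equals $2$ at the other primes. Then $\chi(\tau)-1\in w\widehat\Z^*$.

Suppose that the class of $z$ lies in $V^H$, and put $c(\sigma)=\sigma(z)/z\in\mu$. Since $H$ is abelian,
$$c(\sigma)^{\chi(\tau)-1}=\sigma(c(\tau))/c(\tau)\qquad(\sigma\in H).$$
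So $c^w$ is the coboundary of a root of unity, that is, $z^w\in M^*\mu$. As $V$ is torsion-free, $V^H$ embeds in $M^*/t(M^*)$. The latter group is free, because the unit group of $M$ is finitely generated by Dirichlet's theorem and the group of fractional ideals is free. Lemma 2.1 applies.

\medskip
Statements of the following kind appear in [17] and [13].

\stat{Corollary 2.3.}{Let $D$ be an isolated subgroup of finite rank in $\overline\Q^*$ and let $L=\Q(D)$. Then every subgroup of rank one in $L^*/D$ is cyclic.}

\pf Let $y\in L^*\setminus D$. Choose a number field $F$ containing $y$ and a maximal independent subset of $D$, and put $M=F(\mu)$. The extension $M(D)/M$ is radical. By lemma 1.1, the isolator of $D\langle y\rangle$ in $L^*$ is contained in $M^*D$. Now $M^*D/D$ is the quotient of the free group $M^*/\mu$ by an isolated subgroup of finite rank. Such a subgroup is a direct factor, so $M^*D/D$ is free and the assertion follows.

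\stat{Lemma 2.4.}{Let $M/L$ be a finite Galois extension. Let $W$ be a subgroup such that $t(M^*)\le W\le\is_{M^*}(L^*)$ and $M^*/W$ is free. Then $M^*/\is_{M^*}(L^*)$ is free.}

\pf Consider the homomorphism $z\mapsto(\sigma(z)/z)_{\sigma\in\Gal(M/L)}$ from $M^*$ to a finite direct power of $M^*/W$. If $z$ has a power in $L^*$, then every $\sigma(z)/z$ is a root of unity, so $z$ is in the kernel. Conversely, if $z$ is in the kernel, then taking the norm gives $z^{[M:L]}\in L^*W$. So the kernel is $\is_{M^*}(L^*)$.

\medskip
We call a field $L$ \emph{admissible} if it contains all roots of unity of $L^s$ and the group $M^*/\is_{M^*}(L^*)$ is free for every finite separable extension $M$ of $L$. It suffices to verify this for a cofinal family of finite Galois extensions.

\stat{Proposition 2.5.}{Let $L$ be admissible and let $L'$ be a radical extension of $L$. Then $L'^*/\is_{L'^*}(L^*)$ is free and $L'$ is admissible.}

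\pf Write $L'=L(B)$. Let $M/L$ be a finite Galois extension. Then $M'=ML'$ is Galois over $L$, and we put $V=M'^*/\is_{M'^*}(L^*)$.

Let $H$ be an open normal subgroup of $\Gal(M'/L)$ whose fixed field $M_H$ contains $M$. Suppose that the class of $z$ lies in $V^H$. The product of the $H$-conjugates of $z$ lies in $M_H$ and has the same class as a positive power of $z$. Hence $z$ has a positive power in $M_H$. Since $M'=M_H(B)$, lemma 1.1 gives $z\in M_H^*B$. Therefore
$$V^H\cong M_H^*/\is_{M_H^*}(L^*),$$
which is free. Every open subgroup contains such an $H$, so $V$ is free by lemma 2.1.

The case $M=L$ is the first assertion. For general $M$, lemma 2.4 applied to $M'/L'$ with $W=\is_{M'^*}(L^*)$ shows that $M'^*/\is_{M'^*}(L'^*)$ is free. Every finite separable extension of $L'$ lies in some $M'$, so $L'$ is admissible.

\medskip
We now describe the fields from which our transcendental extensions start. A \emph{basic extension} of $K$ is a field $E$ with a subgroup $C\le E^*$ of \emph{monomials}, of one of two types.
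\begin{itemize}
\item[(I)] $E=K(t)$ with $t$ transcendental, and $C=K^*\langle t\rangle$.
\item[(II)] $\operatorname{char}K=p>0$ and $E=\bigcup_{n\ge0}K(t_n)$, where $t_0$ is transcendental and $t_{n+1}^p\in K^*t_n$. Here $C=\bigcup_nK^*\langle t_n\rangle$, and we require that $C^{(p)}\le K^*$.
\end{itemize}
A root of a monomial in a rational function field is a monomial, so $C$ is isolated in $E^*$. The requirement in (II) therefore says that no element $ct_0^j$ with $c\in K^*$ and $j\ne0$ is a $p^n$-th power in $E$ for all $n$.

In type (II), a place over $K$ of an algebraic extension of $K(t_0)$ is called \emph{ordinary} if $t_0$ is a unit at it.

\stat{Lemma 2.6.}{Let $E$ be a basic extension of $K$. Then $E^*/C$ is free and $EK^s$ is a basic extension of $K^s$. In type (II), every ordinary place of $E$ has cyclic value group, and $(E^*)^{(p)}\le K^*$.}

\pf Type (I) is clear, so consider type (II). Let $f\ne t_0$ be a monic irreducible polynomial in $K[t_0]$. Its place extends uniquely to $E$, and in $K[t_n]$ we have $f=c_nf_n^{e_n}$ with $c_n\in K^*$, $f_n$ irreducible and $e_n$ a power of $p$. So the ratio of two distinct terms of $f$ is an $e_n$-th power in $E$. By the requirement in (II), the $e_n$ are bounded, and the value group is cyclic.

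The elements of $E$ which are units at all ordinary places are the monomials. Hence taking divisors embeds $E^*/C$ in a free group. In particular $(E^*)^{(p)}=C^{(p)}\le K^*$.

Finally, suppose that $ct_0^j$, with $c\in(K^s)^*$ and $j\ne0$, is a $p^n$-th power in $EK^s$ for all $n$. The same then holds for the product of its conjugates over $E$, which is a nonconstant monomial of $E$. Since $EK^s/E$ is separable, the $p^n$-th roots of this product lie in $E$. This is a contradiction.

\medskip
Kummer theory does not apply to the inseparable extensions in type (II). We replace it by an argument with a logarithmic derivative, suggested by the method of Ax [2].

\stat{Proposition 2.7.}{A basic extension $E$ of a separably closed field $K$ is admissible.}

\pf Let $M/E$ be a finite Galois extension. The field $K$ is algebraically closed in $E$, and hence in $M$, because $M/E$ is separable. In type (I), taking divisors shows that $M^*/K^*$ is free, and lemma 2.4 applies. Assume that $E$ has type (II).

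We first note that the perfect field $M_\infty=\bigcap_nM^{p^n}$ lies in $K$. Indeed, the coefficients of the minimal polynomial over $E$ of an element of $M_\infty$ lie in $M_\infty\cap E=\bigcap_nE^{p^n}$, and this field lies in $K$ by lemma 2.6.

Let $M_0$ be the separable closure of $K(t_0)$ in $M$, and put $M_n=M_0(t_n)$. Then $M_0$ is finite over $K(t_0)$, and $M=\bigcup_nM_n$. The extension $M_n/M_0$ is simple and purely inseparable of degree $p^n$, so its only intermediate fields are $M_0,\dots,M_n$.

Let $U$ be the group of elements of $M$ which are units at all ordinary places, and put $U_0=U\cap M_0$. By lemma 2.6 the ordinary places of $M$ have cyclic value groups, so $M^*/U$ is free. Only finitely many places of $M_0$ are not ordinary, so $U_0/K^*$ is finitely generated. The group $U/K^*$ is torsion-free and $U/U_0$ is a $p$-group. Thus $U/U_0$ is the direct product of a finite group and finitely many quasicyclic groups. The $t_n$ generate one quasicyclic subgroup. We show that it is the whole divisible part.

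Let $w_1\in U$ represent an element of order $p$ in the divisible part. Choose $w_n\in U$ with $w_{n+1}^p\in w_nU_0$, and put
$$v_n=w_n^{p^n}\in U_0,\qquad z_n=t_n^{p^n}\in K^*t_0\qquad(n\ge1).$$
Then $v_n\in v_1U_0^p$.  Also $w_n$ has degree at most $p^n$ over $M_0$, so $w_n\in M_n$ and
$$v_n\in M_n^{p^n}=M_0^{p^n}(z_n).$$
Let $\partial$ be the $K$-derivation of $M_0$ with $\partial t_0=t_0$. It vanishes on $M_0^p$, and $\partial z_n=z_n$. So it preserves $M_0^{p^n}(z_n)$, and
$$f=\partial v_1/v_1=\partial v_n/v_n\in M^{p^n}\qquad\text{for all }n.$$
Hence $f\in M_\infty=M_\infty^p\subseteq M_0^p$. Write $v_1=\sum_{i=0}^{p-1}c_iz_1^i$ with $c_i\in M_0^p$. The equation $\partial v_1=fv_1$ gives $(i-f)c_i=0$ for all $i$, so only one $c_i$ is nonzero. Taking $p$-th roots, we obtain $w_1\in t_1^iU_0$. Thus the divisible part of $U/U_0$ has only one subgroup of order $p$, as required.

It follows that $U/U_0C$ is finite, so $U/C$ is finitely generated. Put $W=\is_{M^*}(C)\le U$. The groups $U/W$ and $M^*/U$ are free, hence so is $M^*/W$. Lemma 2.4 completes the proof.

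\head{3. Subgroups realized by algebraic extensions of the rationals.}

In this section $G$ satisfies (A1)--(A3). We put $\delta=\delta(G)$ and identify $T=t(G)$ with a subgroup of $\mu$. The $q$-component of $T$ is denoted by $T_q$. It is infinite for $q\in\delta$.

As $\mu$ is divisible, the inclusion $T\le\mu$ extends to a homomorphism $G\to\mu$. This embeds $G$ in the divisible group $\widetilde G=\mu\times(G\otimes\Q)$, in such a way that $G\cap\mu=T$ and $\widetilde G/G$ is a torsion group. We first construct an automorphism of $\widetilde G$ which will serve as a model for a Galois automorphism.

\stat{Lemma 3.1.}{There is an automorphism $s$ of $\widetilde G$ with the following properties:\\
(i) $s$ fixes every element of $G$, and its group of fixed points in $\mu$ is $T$;\\
(ii) every orbit of $s$ is finite, and its length has no prime divisor in $\delta$;\\
(iii) if $\zeta^m=1$ and the order of $\zeta$ has no prime divisor in $\delta$, then $s(b)=\zeta b$ for some $b\in\widetilde G$ with $b^m\in G$.}

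\pf Define $u=(u_q)\in\prod_q\Z_q^*$ as follows. If $T_q$ is infinite, put $u_q=1$. If $T_q$ is finite and nontrivial, put $u_q=1+|T_q|$. If $T_q=1$, then (A3) provides a prime $\ell\notin\delta$ dividing $q-1$, and we take $u_q$ of order $\ell$. The fixed points of $\zeta\mapsto\zeta^u$ in $\mu$ are exactly the elements of $T$. Moreover, the order of $u$ modulo any positive integer has no prime divisor in $\delta$.

We define a homomorphism $h:\widetilde G/G\to\mu$ on each primary component $P_q$ of the divisible group $\widetilde G/G$.
\begin{itemize}
\item If $T_q$ is finite, extend to $P_q$ the injective homomorphism $\zeta\mapsto\zeta^{u_q-1}$ defined on the $q$-component of $\mu/T$.
\item If $T_q$ is infinite and $q\notin\delta$, then $G^q\ne G$, so $P_q\ne1$. Choose $h$ on $P_q$ to be injective on some quasicyclic subgroup.
\item If $q\in\delta$, then $P_q=1$.
\end{itemize}
Put $s(z)=z\,h(zG)$. This homomorphism acts as $u$ on $\mu$ and trivially on $\widetilde G/\mu$. So it is an automorphism, and it satisfies (i).

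For each $q\notin\delta$, the map $h$ takes a quasicyclic subgroup of $P_q$ isomorphically onto the $q$-component of $\mu$. This gives (iii).

For $z\in\widetilde G$, let $n$ be the order of $h(zG)$ and let $e$ be the order of $u$ modulo $n$. Then $s^e(z)/z$ is an $n$-th root of unity fixed by $s^e$, so $s^{en}(z)=z$. Neither $e$ nor $n$ has a prime divisor in $\delta$, which proves (ii).

\medskip
Let $A$ be an isolated subgroup of finite rank in $G$, and put $\widetilde A=\is_{\widetilde G}(A)$. An embedding $\iota:\widetilde A\to\overline\Q^*$ which is the identity on $\mu$ is called \emph{good} if
\begin{itemize}
\item[(a)] $\sigma\iota=\iota s$ for some $\sigma\in\Gal(\overline\Q/\Q)$;
\item[(b)] $\iota(A)$ is isolated in $\Q(\iota(A))^*$.
\end{itemize}
By (a), the field $\Q(\iota(A))$ is fixed by $\sigma$, so its group of roots of unity is $T$.

\stat{Lemma 3.2.}{Let $\iota$ be a good embedding for $A$, and let $y\in\Q(\iota(A))^*\setminus\iota(A)$. Let $H$ be a subgroup of finite rank in $G$ containing $A$. Then there is $g\in G\setminus\is_G(H)$ such that $\iota$ extends to a good embedding $\iota'$ for $A'=\is_G(A\langle g\rangle)$ with $y\in\iota'(A')$.}

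\pf Identify $\widetilde A$ with its image $D$, which is isolated in $\overline\Q^*$. Put $K=\Q(A)$ and $L=\Q(D)$. By (b), $K^*/A$ is a subgroup of $L^*/D$. Corollary 2.3 gives elements $x\in K^*$ and $z\in L^*$ such that
$$\is_{K^*}(A\langle y\rangle)=A\times\langle x\rangle,\qquad
\is_{L^*}(D\langle y\rangle)=D\times\langle z\rangle. \eqno(1)$$
Since $D$ is divisible, we can choose $z$ so that $x=z^m$ for some $m\ge1$.

Take $\sigma$ as in (a). In the procyclic group generated by $\sigma$, write $\sigma$ as the product of its $\delta$-component and its component prime to $\delta$. By lemma 3.1(ii), the first component acts trivially on $D$. So we may replace $\sigma$ by the second, and assume that the lengths of its orbits on $\overline\Q$ have no prime divisor in $\delta$.

As $\sigma$ fixes $x$, the element $\zeta=\sigma(z)/z$ satisfies $\zeta^m=1$. Let $\ell\in\delta$ and let $\zeta_\ell$ be the $\ell$-component of $\zeta$. It is fixed by $\sigma$, so the $\ell$-component of $\sigma^k(z)/z$ is $\zeta_\ell^k$. Taking for $k$ the length of the orbit of $z$, we obtain $\zeta_\ell=1$. Lemma 3.1(iii) now gives $b\in\widetilde G$ with $s(b)=\zeta b$ and $b^m\in G$. Multiplying $b$ by an element of $G$ preserves these properties. By (A2), we may therefore assume that $g=b^m$ does not lie in $\is_G(H)$.

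Choose homomorphisms $r\mapsto b^r$ from $\Q$ to $\widetilde G$ and $r\mapsto z^r$ from $\Q$ to $\overline\Q^*$ which send $1$ to $b$ and to $z$. Then $\widetilde{A'}=\widetilde A\times b^{\Q}$. Extend $\iota$ by $\iota'(b^r)=z^r$. This is an embedding, because $z$ has infinite order modulo $D$. Since $\iota'(g)=x$, we have $y\in\iota'(A')$.

To verify (a), consider the homomorphisms from $\Q$ to $\mu$ given by
$$c_1(r)=s(b^r)/b^r,\qquad c_2(r)=\sigma(z^r)/z^r.$$
They agree on $\Z$. By (1), $z$ is not an $\ell$-th power in $L$ for any prime $\ell$. Since $\mu\subset L$, Kummer theory gives $\tau\in\Gal(\overline\Q/L)$ with
$$\tau(z^r)=c_1(r)c_2(r)^{-1}z^r\qquad(r\in\Q).$$
Then $\tau\sigma\iota'=\iota's$.

To verify (b), identify $A'$ with its image and put $K'=\Q(A')=K(A')$. This is a radical extension of $K$, and by (a) its roots of unity lie in $K$. Suppose that $v\in K'^*$ has a positive power in $A'$. Then it has a positive power in $K^*$, so lemma 1.1 gives $v=ka$ with $k\in K^*$ and $a\in A'$. A positive power of $k$ lies in $A\langle x\rangle$. By (1), $k\in A\langle x\rangle$, and hence $v\in A'$.

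\stat{Theorem 3.3.}{Let $G$ satisfy (A1)--(A3). Then there are an algebraic extension $K$ of $\Q$ and an isolated subgroup $A$ of $G$ such that $K^*\cong A$ and $G/A$ has rank $|G|$.}

\pf Every automorphism of $\mu$ is induced by an element of $\Gal(\overline\Q/\Q)$. So the identity map of $\mu$ is a good embedding for $A_0=T$. Fix an enumeration of $\overline\Q^*$ by the positive integers.

Suppose that we have a good embedding $\iota_n$ for $A_n$, and elements $e_1,\dots,e_n\in G$ independent modulo $A_n$. The set $\Q(\iota_n(A_n))^*\setminus\iota_n(A_n)$ is nonempty, because $\Q^*$ has infinite rank. Apply lemma 3.2 to its first element $y$ and to $H=A_n\langle e_1,\dots,e_n\rangle$. We obtain $A_{n+1}$ and $\iota_{n+1}$. The $e_i$ remain independent modulo $A_{n+1}$, and by (A2) we can add one more independent element $e_{n+1}$.

Put $A=\bigcup_nA_n$ and $K=\bigcup_n\Q(\iota_n(A_n))$. An element of $K^*$ has only finitely many predecessors in the enumeration, so it lies in some $\iota_n(A_n)$. Hence $K^*\cong A$. The $e_i$ show that $G/A$ has infinite rank. Since $A$ is countable, this rank equals $|G|$.

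\head{4. Extending a realization to the whole group.}

In this section the characteristic is fixed. For an abelian group $G$, let $V(G)$ be the vector space $G\otimes\Q$ in characteristic zero, and the vector space $G/G^p$ in characteristic $p$. For $Y\subseteq G$, let $[Y]$ be the span of the image of $Y$ in $V(G)$. A family $X$ of elements of $G$ is \emph{independent over} $Y$ if it is linearly independent in $V(G)/[Y]$.

A \emph{partial realization} of $G$ is a field $K$ together with an identification of $K^*$ with an isolated subgroup of $G$. In characteristic $p$ we also require that $G^{(p)}\le K^*$.

\stat{Lemma 4.1.}{Let $K$ be a partial realization of $G$, and let $g\in G\setminus K^*$. In characteristic zero put $C=K^*\langle g\rangle$. In characteristic $p$ let $C$ consist of the $z\in G$ such that $z^{p^n}\in K^*\langle g\rangle$ for some $n$. Let $X$ be a family of cardinality $|G|$ which is independent over $C$. Then $K$ extends to a partial realization $K'$ such that $g\in K'^*$ and $[K'^*]\subseteq[C\cup X]$.}

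\pf We first construct a basic extension $L_0$ of $K$ whose group of monomials is $C$. The group $C/K^*$ is infinite cyclic or isomorphic to $\Z[1/p]$. In the first case $C=K^*\times\langle t\rangle$, and we put $L_0=K(t)$. In the second case $C$ is the union of groups $K^*\times\langle t_n\rangle$ with relations $t_{n+1}^p=a_nt_n$, where $a_n\in K^*$. The same relations define embeddings of rational function fields $K(t_n)\subset K(t_{n+1})$, and we let $L_0$ be their union. It is basic because $C^{(p)}\le G^{(p)}\le K^*$.

Split $X$ into families $X_0,X_1,\dots$ of cardinality $|G|$, and put $A_0=C$. We construct fields $L_0\subseteq L_1\subseteq\cdots$ and subgroups $A_0\le A_1\le\cdots$ of $G$, with compatible embeddings $A_n\le L_n^*$, such that
\begin{itemize}
\item[(a)] $K$ is closed in $L_n$, the field $L_nK^s$ is admissible, and $|L_n|\le|G|$;
\item[(b)] $L_n^*/A_n$ is free;
\item[(c)] $G/A_n$ has no element of order $\operatorname{char}K$, and $[A_n]\subseteq[C\cup X_0\cup\dots\cup X_{n-1}]$.
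\end{itemize}
For $n=0$ these properties follow from the definition of $C$, lemma 2.6 and proposition 2.7.

Suppose that they hold for $n$. Write $L_n^*=A_n\times F$, where $F$ is free. Map a basis of $F$ injectively into $X_n$. Together with the inclusion of $A_n$, this defines a homomorphism $L_n^*\to G$. By (c), the family $X_n$ is independent over $A_n$, so in characteristic zero the homomorphism is injective.

In characteristic $p$, suppose that $z^p=a\prod x_i^{e_i}$ with $z\in G$, $a\in A_n$ and distinct $x_i\in X_n$. By independence, $p$ divides every $e_i$. Then (c) gives $z\in A_n\prod x_i^{e_i/p}$. Applying this repeatedly with $z=1$, we see that the homomorphism is injective. For general $z$ it shows that the cokernel has no element of order $p$.

Identify $L_n^*$ with its image and put $A_{n+1}=\is_G(L_n^*)$. Then $[A_{n+1}]=[L_n^*]$, so (c) holds for $n+1$. The group $B=A_{n+1}$ satisfies the hypotheses of lemma 1.2 for $L_n/K$. We obtain a radical extension $L_{n+1}=L_n(A_{n+1})$, in which $K$ is closed, such that
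$$L_{n+1}\cap L_nK^s=L_n,\qquad \is_{L_{n+1}^*}(L_n^*)=A_{n+1}. \eqno(2)$$
By proposition 2.5, the field $L_{n+1}K^s$ is admissible, so (a) holds. By the same proposition, the quotient of $(L_{n+1}K^s)^*$ by the isolator of $(L_nK^s)^*$ is free. By (2), the group $L_{n+1}^*/A_{n+1}$ embeds in this quotient. So (b) holds as well.

Put $K'=\bigcup_nL_n$. Since $A_n\le L_n^*\le A_{n+1}$, we have $K'^*=\bigcup_nA_n$. This subgroup is isolated in $G$ and has the required properties.

\stat{Theorem 4.2.}{Let $K$ be a partial realization of an infinite abelian group $G$, and suppose that $V(G)/[K^*]$ has dimension $|G|$. Then $K$ extends to a field whose multiplicative group is $G$.}

\pf Put $\kappa=|G|$ and write $G=\{g_\alpha:\alpha<\kappa\}$. Choose a family of cardinality $\kappa$ which is independent over $K^*$, and split it into families $X_\alpha$ $(\alpha<\kappa)$, each of cardinality $\kappa$. We construct an ascending chain of partial realizations $K_\alpha$ $(\alpha\le\kappa)$ and subspaces $V_\alpha$ of dimension at most one, such that $K_0=K$, $g_\alpha\in K_{\alpha+1}^*$ and
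$$[K_\alpha^*]\subseteq[K^*]+\sum_{\beta<\alpha}\bigl([X_\beta]+V_\beta\bigr). \eqno(3)$$
At limit ordinals we take unions. If $g_\alpha\in K_\alpha^*$, we put $K_{\alpha+1}=K_\alpha$ and $V_\alpha=0$.

Otherwise, form the group $C$ of lemma 4.1 from $K_\alpha$ and $g_\alpha$. The quotient $C/K_\alpha^*$ is locally cyclic, so $[C]=[K_\alpha^*]+V_\alpha$ with $\dim V_\alpha\le1$. The family $X_\alpha$ is independent modulo $[K^*]+\sum_{\beta<\alpha}[X_\beta]$, while $\sum_{\beta\le\alpha}V_\beta$ has dimension less than $\kappa$. By (3), some subfamily of $X_\alpha$ of cardinality $\kappa$ is independent over $C$. Lemma 4.1 provides $K_{\alpha+1}$, and (3) is preserved. Finally, $K_\kappa^*=G$.

\head{5. The characterization of multiplicative groups of fields.}

\stat{Theorem 5.1.}{An abelian group $G$ is isomorphic to the multiplicative group of a field of characteristic zero if and only if it satisfies (A1)--(A3).}

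\pf Let $G=K^*$ with $\operatorname{char}K=0$. Finite subgroups of $K^*$ are cyclic and $K^*$ contains $\Q^*$, so (A1) and (A2) hold. Suppose that $K$ does not contain a primitive $q$-th root of unity $\zeta$, where $q$ is prime. The extension $K(\zeta)/K$ is cyclic and nontrivial, and its degree divides $q-1$. So $K$ has a cyclic extension of some prime degree $\ell$ dividing $q-1$. If $\ell$ belonged to $\delta(G)$, this extension would be generated by an $\ell$-th root of an element of $K^*$, and all such roots would lie in $K$. Hence $\ell\notin\delta(G)$, which proves (A3).

Conversely, let $G$ satisfy (A1)--(A3). Theorem 3.3 gives a partial realization of $G$ to which theorem 4.2 applies.

\stat{Theorem 5.2.}{An abelian group $G$ is isomorphic to the multiplicative group of a field of characteristic $p>0$ if and only if it satisfies (B1)--(B3).}

\pf An element of order $n$ in $\overline\F_p^{\,*}$ generates the field with $p^f$ elements, where $f$ is the order of $p$ modulo $n$. Thus (B1) says exactly that $t(G)\cong k^*$ for an algebraic extension $k$ of $\F_p$.

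Let $G=K^*$ with $\operatorname{char}K=p$. Then (B1) holds, with $k$ the algebraic closure of $\F_p$ in $K$. The group $G^{(p)}$ is the multiplicative group of the field $\bigcap_nK^{p^n}$. This field is algebraic over $\F_p$ or contains a rational function field, which gives (B2). If $G^p\ne G$, then $K$ is infinite and we can choose $t\in K\setminus K^p$. The elements $t+c$, for $c\in K^p$, are distinct modulo $G^p$, because $1$ and $t$ are linearly independent over $K^p$. This gives (B3).

Conversely, let $G$ satisfy (B1)--(B3), and identify $T=t(G)$ with $k^*$. Since $G$ has no element of order $p$, the subgroup $N=G^{(p)}$ is isolated and uniquely $p$-divisible. We first realize $N$.

If $N$ has rank zero, then $N=k^*$. Otherwise let $Y$ be a maximal independent subset of $N$. It is infinite by (B2). Let $N_1$ consist of the $z\in N$ such that $z^n\in T\langle Y\rangle$ for some $n$ prime to $p$. The group $N_1/T$ lies between the free $\Z$-module and the free $\Z_{(p)}$-module with basis $Y$. Hence $N_1^{(p)}=T$, and $N_1/N_1^p$ has dimension $|Y|=|N_1|$. Theorem 4.2, applied to $k$ and $N_1$, gives a field with multiplicative group $N_1$. The multiplicative group of its perfect closure $K$ is the direct limit of copies of $N_1$ under the $p$-th power map. This limit is $N$, because $N$ is uniquely $p$-divisible and $N/N_1$ is a $p$-group.

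In both cases we have a field $K$ with $K^*=N$. If $G^p=G$, then $G=N$ and we are done. Otherwise $G$ is infinite and $K$ is a partial realization of $G$ with $[K^*]=0$. By (B3), theorem 4.2 applies.

\medskip
The first consequence shows that, in the presence of an element of order $2$, infinite rank is usually the only restriction on a group with locally cyclic torsion subgroup.

\stat{Corollary 5.3.}{Let $G$ be an abelian group of infinite rank. Suppose that $t(G)$ is locally cyclic, has an element of order $2$ and has no quasicyclic subgroup. Then $G$ is the multiplicative group of a field of characteristic zero. In particular, this holds for $\{\pm1\}\times H$, where $H$ is any torsion-free group of infinite rank.}

\pf The set $\delta(G)$ is empty, so (A3) concerns only $q=2$. Apply theorem 5.1.

\stat{Corollary 5.4.}{A torsion-free abelian group $G$ is the multiplicative group of a field if and only if both of the following hold:\\
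(i) $G^{(2)}$ is trivial or has infinite rank;\\
(ii) $G^2=G$ or $|G/G^2|=|G|$.}

\pf A field with torsion-free multiplicative group has characteristic $2$, and the trivial group satisfies (B1) for $p=2$. Apply theorem 5.2.

\medskip
The last corollary settles the case left open in [3].

\stat{Corollary 5.5.}{Every isolated subgroup $H$ of infinite rank in the additive group of $3$-adic integers is isomorphic to the multiplicative group of a field. Hence there exist both countably infinite and uncountable fields with indecomposable multiplicative group.}

\pf The group $H$ is torsion-free and $2$-divisible, so corollary 5.4 applies. In additive notation, $H/3H$ has order $3$. In any direct decomposition of $H$ into two factors, one factor is therefore $3$-divisible, and hence zero.

\bigskip
\begin{center}
REFERENCES
\end{center}
\begin{enumerate}
\item Adler, A. On the multiplicative semigroups of rings. Comm. Algebra, 1978, V. 6.
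\item Ax, J. On Schanuel's conjectures. Ann. of Math. 1971, V. 93, P. 252--268.
\item Chebolu, S.K.; Lockridge, K. Fields with indecomposable multiplicative groups. Expo. Math. 2016, V. 34.
\item Contessa, M.; Mott, J.; Nichols, W. Multiplicative groups of fields. In: Advances in commutative ring theory. New York: Dekker; 1999.
\item Dicker, R.M. A set of independent axioms for a field and a condition for a group to be the multiplicative group of a field. Proc. London Math. Soc. 1968, V. 18, P. 114--124.
\item Fuchs, L. Abelian groups. Oxford: Pergamon Press; 1960.
\item Iwasawa, K. A note on Kummer extensions. J. Math. Soc. Japan, 1953, V. 5, P. 253--262.
\item Kneser, M. Lineare Abh\"angigkeit von Wurzeln. Acta Arith. 1975, V. 26, P. 307--308.
\item May, W. Multiplicative groups of fields. Proc. London Math. Soc. 1972, V. 24, P. 295--306.
\item May, W. Fields with free multiplicative groups modulo torsion. Rocky Mountain J. Math. 1980, V. 10, P. 599--604.
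\item N\"obeling, G. Verallgemeinerung eines Satzes von Herrn E. Specker. Invent. Math. 1968, V. 6, P. 41--55.
\item Oman, G. Divisible multiplicative groups of fields. J. Algebra, 2016, V. 453.
\item Pottmeyer, L. Fields generated by finite rank subgroups of $\overline\Q^*$. Int. J. Number Theory, 2021, V. 17.
\item Sabbagh, G. How not to characterize the multiplicative groups of fields. J. London Math. Soc. (2), 1969, V. 1.
\item Skolem, Th. On the existence of a multiplicative basis for an arbitrary algebraic field. Norske Vid. Selsk. Forh. 1947, V. 20.
\item Tushev, A.V. On controllers of prime ideals in group algebras of torsion-free abelian groups of finite rank. arXiv preprint, October 2003.
\item Zilber, B. Covers of the multiplicative group of an algebraically closed field of characteristic zero. J. London Math. Soc. 2006, V. 74, P. 41--58.
\end{enumerate}

\end{document}
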